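\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\Js}{\mathcal{J}}
\newcommand{\Zy}{\mathcal{C}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Sharp regularity in time for the boundedness of solutions of superlinear second order ODEs}
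\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how regular the periodic coefficients of the equation $\ddot x+\sum_{l=0}^{2n+1}p_l(t)x^l=0$, with $p_{2n+1}>0$, have to be in order to guarantee that all solutions are bounded. Let $s_l=\frac{l-1}{n}-\frac12$. All solutions are bounded if each $p_l$ belongs to $L^2\cap H^{s_l}$. Whenever $s_l>0$, a single coefficient in the H\"older--Zygmund class of the same order $s_l$ can produce an unbounded solution. This settles, in both the Sobolev and the H\"older scale, the regularity question raised by Dieckerhoff and Zehnder in 1987.
\end{abstract}

\section{Introduction}

This paper concerns the superlinear equation
\begin{equation}\label{eq:ode}
\ddot x+p_{2n+1}(t)x^{2n+1}+p_{2n}(t)x^{2n}+\dots+p_1(t)x+p_0(t)=0\,,\qquad n\geq1\,,
\end{equation}
where the coefficients are periodic, say of period one, and $p_{2n+1}$ is positive. We look for the least regularity of the coefficients under which every solution is \emph{bounded}, that is, defined on $\R$ with $\sup(\abs x+\abs{\dot x})<+\infty$.

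The boundedness problem for superlinear oscillators goes back to Littlewood \cite{Lit}. The first positive answer is due to Morris \cite{Mor}, for $\ddot x+2x^3=p(t)$ with $p$ continuous. Dieckerhoff and Zehnder \cite{DZ} treated \eqref{eq:ode} with $p_{2n+1}=1$ and smooth coefficients, and asked whether boundedness is really related to smoothness in time. Their requirement was lowered to $C^{5+\epsilon}$ by Laederich and Levi \cite{LL} and, for $p_{2n+1}=1$, to $C^2$ by Yuan \cite{Yu98,Yu00}. Liu \cite{Liu} showed that continuity is enough when only $p_0$ and $p_1$ depend on time. We refer to \cite{Levi} for non-polynomial potentials.

Some regularity is certainly needed. Coffman and Ullrich \cite{CU} found a continuous positive leading coefficient for which a solution blows up in finite time. Levi and You \cite{LY} and Wang \cite{Wang} obtained unbounded solutions from a continuous coefficient $p_l$, for suitable $l\geq n+2$; see also \cite{SL}. Blow-up is also the obstacle addressed by Gidoni \cite{Gid}, who finds a periodic solution of a general superlinear equation under a weak continuability condition, and points out how little is known on boundedness when the superlinear term depends on time.

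We show that the threshold for the coefficient $p_l$ is
\begin{equation}\label{eq:sl}
s_l=\frac{l-1}{n}-\frac12\,.
\end{equation}
All solutions are bounded if each $p_l$ has $s_l$ derivatives in $L^2$, square integrability being sufficient when $s_l\leq0$ (Theorem~\ref{th:bdd}). For each $l$ with $s_l>0$, there is instead a coefficient $p_l$ of H\"older--Zygmund class $s_l$ for which all solutions are global and one of them tends to infinity (Theorem~\ref{th:unb}). Together, these results give necessary and sufficient conditions on the Sobolev and H\"older exponents, endpoints included (Corollary~\ref{cor:iff}). In particular:
\begin{itemize}
\item continuity of $p_l$ is sufficient exactly when $l\leq n/2+1$;
\item class $C^1$ is sufficient exactly when $l\leq 3n/2+1$;
\item class $H^{3/2}$ is always sufficient, whereas for the leading coefficient class $C^{3/2}$ is not.
\end{itemize}

Theorem~\ref{th:unb} conflicts with two sufficient conditions stated in \cite{Yu17,LLS}, as we understand them. We discuss this in Remark~\ref{rem:conflict}.

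Both proofs start from one normal form, which describes the solutions of frequency about $\omega$ as a perturbation of an integrable system with twist of order $\omega$. A direct use of Moser's twist theorem requires the perturbation to be $o(\omega^{-1})$. Our key observation is that $o(\omega^{-1/2})$ in $L^2$ is enough. Indeed, by an orthogonality argument, such a perturbation has little effect on most action levels, and a single good level provides an invariant curve. Conversely, a perturbation of order $\omega^{-1/2}$ whose frequency sweeps through all the resonances acts on every level.

Finally, periodic solutions survive well below the threshold. By Proposition~\ref{prop:per}, infinitely many of them exist as soon as the coefficients are continuous. Thus the continuability condition (A5$^*$) of \cite{Gid} is automatic for such equations.

\section{Notation and preliminary results}\label{sec:prel}

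We write $L^2$, $H^s$ and $C^\gamma$ for the Lebesgue, Sobolev and H\"older spaces of $1$-periodic functions. For integer $\gamma$, the space $C^\gamma$ has its classical meaning. For $0<s<2$, the H\"older--Zygmund class $\Zy^s$ consists of the continuous $1$-periodic functions with
\[
\abs{p(t+h)-2p(t)+p(t-h)}\leq C\abs h^s .
\]
Recall that $\Zy^s=C^s$ if $s\neq1$, and that $\Zy^s\subset C^\gamma\cap H^\gamma$ if $0\leq\gamma<s$. Moreover, $C^\gamma\subset H^s$ if $s<\gamma$, or if $s=\gamma$ is an integer.

Solutions are meant in the Carath\'eodory sense. We set $\T=\R/2\pi\Z$ and write Hamilton's equations as $\dot\theta=H_I$, $\dot I=-H_\theta$. For a function $R$ of time and other variables, $\norm{R(t)}_{C^k}$ is its norm in the other variables at fixed $t$.

We use two classical results. For the first see \cite{Moser}, and for the second \cite[Ch.~VIII, \S1.2]{Stein}.

\begin{theorem}[Moser]\label{th:moser}
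Let $0<q_-\leq q_+$. There are an integer $k\geq1$ and $\epsilon>0$ with the following property. If a smooth exact symplectic map $\T\times[-1,1]\to\T\times\R$ is $\epsilon$-close in $C^k$ to $(\theta,y)\mapsto(\theta+\alpha+qy,y)$, for some $\alpha\in\R$ and $q\in[q_-,q_+]$, then it has an invariant curve which is a graph over $\T$.
\end{theorem}

\begin{lemma}[van der Corput]\label{lem:vdc}
Let $\Phi$ be a smooth real function and $a$ a $C^1$ function on a subinterval of $[0,1]$. If $\abs{\Phi''}\geq\lambda>0$, then $\abs{\int ae^{i\Phi}}\leq C\lambda^{-1/2}\norm a_{C^1}$. If $\Phi'$ is monotone and $\abs{\Phi'}\geq\lambda>0$, then $\abs{\int ae^{i\Phi}}\leq C\lambda^{-1}\norm a_{C^1}$. The constant $C$ is absolute.
\end{lemma}

Given $\omega\geq1$, we put $x=\omega^{1/n}X$, $\dot x=\omega^{1+1/n}Y$ and $Z=(X,Y)$. Then \eqref{eq:ode} becomes the system with Hamiltonian $\omega\En(Z,b(t))$, where
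\begin{equation}\label{eq:scaled}
\En(Z,b)=\frac{Y^2}{2}+b\cdot W(Z)\,,\qquad W_l(Z)=\frac{X^{l+1}}{l+1}\,,\qquad b_l(t)=\omega^{s_l-3/2}p_l(t)\,,
\end{equation}
for $l=0,\dots,2n+1$. The next lemma is the first step of the classical adiabatic normal form \cite{Arn}. We perform it along a smooth path $\beta$, which will be an approximation of $b$. A smoothing of the coefficients adapted to the amplitude also appears in \cite{Yu17}.

\begin{lemma}\label{lem:nf}
Let $\Ks\subset\{0\}^{2n+1}\times(0,+\infty)$ be a compact segment or a point, let $J\subset(0,+\infty)$ be a compact interval, and set $\A=\T\times J$. There are $\eta>0$ and symplectic embeddings $\Psi_{\beta,v}\colon\A\to\R^2\setminus\{0\}$, winding once around the origin and depending smoothly on the parameters
\begin{equation}\label{eq:range}
\beta,v\in\R^{2n+2}\,,\qquad\dist(\beta,\Ks)\leq\eta\,,\qquad\abs v\leq\eta\,,
\end{equation}
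with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $\Psi_{\beta,0}$ gives action-angle coordinates $(\theta,I)$ for $\En(\cdot,\beta)$, with $\theta=0$ on the positive $X$-axis. The energy $h(I,\beta)=\En(\Psi_{\beta,0}(\theta,I),\beta)$ satisfies $h_I>0$ and $h_{II}>0$.
\item Let $\beta(t)$ be smooth, let $v=\dot\beta/\omega$, and assume \eqref{eq:range} at all times. The substitution $Z=\Psi_{\beta(t),v(t)}(\theta,I)$ leads to the Hamiltonian
\begin{equation}\label{eq:nf}
\omega h(I,\beta(t))+R(t,\theta,I)\,,\qquad R=\omega(b-\beta)\cdot w+\dot v\cdot S+\widetilde R\,.
\end{equation}
Here $w=W\circ\Psi_{\beta,0}$ and $S$ are fixed smooth functions of $(\theta,I,\beta)$, and
\begin{equation}\label{eq:rem}
\norm{\widetilde R(t)}_{C^k}\leq C_k\abs v\bigl(\omega\abs{b-\beta}+\abs{\dot v}+\omega\abs v\bigr)
\end{equation}
for every $k$, with $C_k$ independent of $\omega$ and of the paths $b$ and $\beta$.
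\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta=(0,\dots,0,a)\in\Ks$, the positive levels of $\En(\cdot,\beta)$ are regular closed curves around the origin. By scaling, the one enclosing area $2\pi I$ has energy
\[
h=c_n\,a^{1/(n+2)}I^{(2n+2)/(n+2)} ,\qquad c_n>0\,.
\]
For $\beta$ near $\Ks$ and $I$ in a neighbourhood of $J$ these curves persist, and we obtain smooth action-angle coordinates $\Psi_{\beta,0}$ satisfying (i).

We recall a general fact. Let $\Psi_\mu$ be a smooth family of symplectic embeddings of an annulus, such that the area enclosed by the image of a circle $I=\text{const}$ does not depend on $\mu$. The vector fields $-(D\Psi_\mu)^{-1}\partial_{\mu_i}\Psi_\mu$ are then symplectic with zero flux. Hence they have smooth Hamiltonians $g_i(\theta,I,\mu)$, which we normalize to have zero mean on $\A$. The substitution $Z=\Psi_{\mu(t)}(\theta,I)$ turns a Hamiltonian $H$ into $H\circ\Psi_\mu+\dot\mu\cdot g$.

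Let $g$ correspond to the family $\Psi_{\beta,0}$. Each of these maps conjugates $\theta\mapsto-\theta$ to $Y\mapsto-Y$. So $g_I$ is odd and $g_\theta$ is even in $\theta$, and by our normalization $g$ is odd in $\theta$. We can therefore solve $h_IF_\theta=g$ with $F(\theta,I,\beta)$ smooth and periodic in $\theta$. Let $\Xi_{\beta,v}$ be the time-one map of the Hamiltonian $v\cdot F$, and set $\Psi_{\beta,v}=\Psi_{\beta,0}\circ\Xi_{\beta,v}$. This map is defined on $\A$ for small $v$, and
\[
\En(\Psi_{\beta,v},\beta)=h-v\cdot g+O(\abs v^2)\,,\qquad W\circ\Psi_{\beta,v}=w+O(\abs v)
\]
in every $C^k$ norm. We now apply the general fact with $\mu=(\beta,v)$. The term added to the Hamiltonian has the form $\dot\beta\cdot(g+O(\abs v))+\dot v\cdot(S+O(\abs v))$, which defines $S$. Since $\En(Z,b)=\En(Z,\beta)+(b-\beta)\cdot W(Z)$ and $\dot\beta=\omega v$, the two terms containing $g$ cancel, and (ii) follows.
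\end{proof}

\begin{lemma}\label{lem:trap}
Fix $\Ks$, $J$ and a time interval $\Delta\ni0$. Suppose that, for arbitrarily large $\omega$, there are a path $\beta$ as in Lemma~\ref{lem:nf} and a non-contractible Jordan curve in $\A$ such that the solutions of \eqref{eq:nf} starting on it at $t=0$ remain in $\A$ for all $t\in\Delta$. Then every solution of \eqref{eq:ode} with initial time in $\Delta$ is defined and bounded on $\Delta$.
\end{lemma}

\begin{proof}
At time $t\in\Delta$ those solutions form a Jordan curve in the $Z$-plane. It surrounds the origin and lies in a ring $c\leq\abs Z\leq C$ independent of $\omega$ and $t$. Any given initial datum satisfies $\abs Z<c$ when $\omega$ is large. By uniqueness, the corresponding solution stays inside the moving curve.
\end{proof}

We conclude with coordinates adapted to a given action $I_0$ in the interior of $J$. Set
\begin{equation}\label{eq:B}
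\Theta(t)=\omega\int_0^th_I(I_0,\beta(\tau))\dd\tau\,,\qquad
B(t,\phi)=-\omega\int_0^tR_\theta(\tau,\Theta(\tau)+\phi,I_0)\dd\tau\,.
\end{equation}
Note that $B(t,\cdot)$ has zero mean. We define $\phi$, $y$ and $u$ by
\begin{equation}\label{eq:loc}
\theta=\Theta(t)+\phi\,,\qquad I=I_0+\frac y\omega\,,\qquad y=u+B(t,\phi)\,.
\end{equation}
The system of \eqref{eq:nf} then reads
\begin{equation}\label{eq:locsys}
\begin{cases}
\dot\phi=\omega\bigl[h_I(I,\beta)-h_I(I_0,\beta)\bigr]+R_I(t,\theta,I)\,,\\[1mm]
\dot u=-B_\phi(t,\phi)\,\dot\phi-\omega\bigl[R_\theta(t,\theta,I)-R_\theta(t,\theta,I_0)\bigr]\,.
\end{cases}
\end{equation}
The large term $\omega R_\theta(t,\theta,I_0)$ now acts only through its primitive $B$.

\section{Statement of the main results}\label{sec:main}

We consider the following assumptions on \eqref{eq:ode}, with $s_l$ given by \eqref{eq:sl}.
\begin{enumerate}[label=\textup{(A\arabic*)}]
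\item\label{A1} All the coefficients belong to $L^2$, and $p_{2n+1}$ is continuous and positive.
\item\label{A2} $p_l\in H^{s_l}$ for every $l$ such that $s_l>0$.
\end{enumerate}

\begin{theorem}\label{th:bdd}
If \ref{A1} and \ref{A2} hold, then every solution of \eqref{eq:ode} is defined on $\R$ and bounded.
\end{theorem}

Each of the exponents in \ref{A2} is optimal.

\begin{theorem}\label{th:unb}
Let $n\geq1$ and $n/2+1<l\leq2n+1$, so that $0<s_l\leq3/2$. There exists $p\in\Zy^{s_l}$, with $\abs p<1$, such that all the solutions of
\begin{equation}\label{eq:ex}
\ddot x+x^{2n+1}+p(t)x^l=0
\end{equation}
are defined on $\R$, and one of them satisfies, for some $c,C>0$,
\begin{equation}\label{eq:growth}
c\,t^{2+2/n}\leq\dot x(t)^2+x(t)^{2n+2}\leq C\,t^{2+2/n}\qquad\text{for every $t\geq1$}\,.
\end{equation}
For any given $\gamma\in[0,s_l)$, the function $p$ can be taken arbitrarily small in $C^\gamma$.
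\end{theorem}

\begin{corol}\label{cor:iff}
Let $\gamma_0,\dots,\gamma_{2n+1}\geq0$, and consider the equations \eqref{eq:ode} satisfying \ref{A1}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item All solutions are bounded for every choice of $p_l\in H^{\gamma_l}$ if and only if $\gamma_l\geq s_l$ for each $l$.
\item All solutions are bounded for every choice of $p_l\in C^{\gamma_l}$ if and only if, for each $l$, either $\gamma_l>s_l$ or $\gamma_l=s_l\in\{0,1\}$.
\end{enumerate}
\end{corol}

\begin{proof}
By the inclusions recalled in Section~\ref{sec:prel}, the stated conditions imply \ref{A2}, so Theorem~\ref{th:bdd} applies. If the condition fails for some $l$, then $s_l>0$ and the space prescribed for $p_l$ contains $\Zy^{s_l}$. Theorem~\ref{th:unb} then gives a counterexample in which the other coefficients are constant.
\end{proof}

No such threshold appears for the existence of periodic solutions. The proof of this fact is the usual a priori estimate for action minimizers, cf.~\cite{BK}, applied to \eqref{eq:nf}. A related variational construction of bounded solutions is in \cite{Ver}.

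\begin{prop}\label{prop:per}
If the coefficients are continuous and $p_{2n+1}>0$, then \eqref{eq:ode} has $1$-periodic solutions of arbitrarily large amplitude.
\end{prop}

\begin{proof}
Let $\Ks$ be the range of $(0,\dots,0,p_{2n+1})$, and take $J=[1,3]$, $I_0=2$. Given $\epsilon>0$, let $\beta$ be a mollification of this path, uniformly within $\epsilon$ of it. For large $\omega$, Lemma~\ref{lem:nf} gives $\norm{R(t)}_{C^2}\leq C\epsilon\omega$. All constants in this proof are independent of $\epsilon$ and $\omega$.

We cut off $R$ outside a fixed neighbourhood of $I_0$, and extend $h$ to all $I\in\R$ with $h_{II}$ between two positive constants. For small $\epsilon$, the Hamiltonian $H=\omega[h(I,\beta)-h(I_0,\beta)]+R$ is uniformly convex in $I$. Its Lagrangian $L=\sup_I\{(I-I_0)\dot\theta-H\}$ satisfies
\[
c\,\xi^2-C\epsilon\leq L/\omega\leq C\xi^2+C\epsilon\,,\qquad\text{where }\xi=\dot\theta/\omega-h_I(I_0,\beta(t))\,.
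\]
By the direct method, the action has a minimizer among the loops $\R/\Z\to\T$ of arbitrary degree. This gives a $1$-periodic solution $(\theta,I)$ of the modified system.

On any interval of length $1/(\omega\sqrt\epsilon)<1$, we compare the minimizer with the path having the same endpoints in $\T$ and constant $\xi\in[0,2\pi\sqrt\epsilon)$. It follows that the minimizer has $\abs\xi\leq C\sqrt\epsilon$, and hence $\abs{I-I_0}\leq C\sqrt\epsilon$, at some time in that interval. Since $\abs{\dot I}\leq C\epsilon\omega$, we get $\abs{I-I_0}\leq C\sqrt\epsilon$ at all times. For small $\epsilon$ we have thus solved the original system, with amplitude of order $\omega^{1/n}$.
\end{proof}

\begin{remark}
The value \eqref{eq:sl} has a simple heuristic explanation. A solution of amplitude $A$ has frequency $\omega\approx A^n$. To first order, during one period the term $p_l(t)x^l$ changes this frequency by about $A^{l-1}\abs{\widehat p_l(\omega)}=\omega^{s_l+1/2}\abs{\widehat p_l(\omega)}$. By Chirikov's overlap criterion \cite{Chi}, invariant curves should survive where this number is small. For $p_l\in H^{s_l}$ it is small at most frequencies, whereas for $p_l\in\Zy^{s_l}$ it need not be.
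\end{remark}

\begin{remark}\label{rem:conflict}
For $p_{2n+1}=1$, boundedness has been asserted under assumptions which do not imply \ref{A2}. As we understand those statements, the coefficients with $n+1\leq l\leq2n$ are required to be H\"older continuous with exponent greater than $1-1/n$ in \cite{Yu17}, and of class $C^1$ in \cite{LLS}. The remaining ones are only required to be integrable and continuous, respectively. Since $s_{2n}=3/2-1/n$, Theorem~\ref{th:unb} contradicts the first statement for every $n$, and the second for $n\geq3$. For instance, $\ddot x+x^7+p(t)x^6=0$ has an unbounded solution for some $p\in C^{7/6}$. In particular, when the twist is large, smallness of $R$ in \eqref{eq:nf} does not guarantee invariant curves: in our example $R=O(\omega^{-1/2})$. No result of these two papers is used here.
\end{remark}

\section{Proof of Theorem \ref{th:bdd}}

We apply Lemma~\ref{lem:nf} with $J=[1,4]$ and with $\Ks$ equal to the range of $(0,\dots,0,p_{2n+1})$. Let $q_-$ and $q_+$ be the minimum and maximum of $h_{II}$, and let $k$ be given by Theorem~\ref{th:moser}. In this section constants do not depend on $\omega$, and all limits are taken as $\omega\to+\infty$. We choose
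\[
\beta_l(t)=\omega^{s_l-3/2}\sum_{\abs j\leq\omega}\widehat p_l(j)e^{2\pi ijt}\,,\qquad v=\dot\beta/\omega\,.
\]

\begin{lemma}\label{lem:small}
Condition \eqref{eq:range} holds for large $\omega$, and the function $\rho(t)=\norm{R(t)}_{C^{k+6}}$ satisfies $\norm\rho_{L^2}=o(\omega^{-1/2})$.
\end{lemma}

\begin{proof}
Fix $l$ and write $s=s_l\leq3/2$. Note that $p_l\in L^2\cap H^s$ whatever the sign of $s$. We have
\[
\omega^3\norm{b_l-\beta_l}_{L^2}^2=\omega^{2s}\sum_{\abs j>\omega}\abs{\widehat p_l(j)}^2\to0
\]
and, by dominated convergence,
\[
\omega^{-1}\norm{\ddot\beta_l}_{L^2}^2=(2\pi)^4\sum_{0<\abs j\leq\omega}\Bigl(\frac{\abs j}\omega\Bigr)^{4-2s}\abs j^{2s}\abs{\widehat p_l(j)}^2\to0\,.
\]
Thus both $\omega(b-\beta)$ and $\dot v$ are $o(\omega^{-1/2})$ in $L^2$. Since $v$ has zero mean, also $\norm v_{L^\infty}=o(\omega^{-1/2})$.

Next, $\norm{\beta_l}_{H^1}\leq C\omega^{s-3/2}\max\{1,\omega^{1-s}\}$, which tends to zero for $l\leq2n$. Moreover $\beta_{2n+1}\to p_{2n+1}$ in $H^1$. This proves \eqref{eq:range}, and shows that $\omega v=\dot\beta$ is bounded in $L^2$. Hence $\omega\abs v^2$ is $o(\omega^{-1/2})$ in $L^2$ as well. The conclusion follows from \eqref{eq:nf} and \eqref{eq:rem}.
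\end{proof}

We now let $I_0$ vary in \eqref{eq:B}, and set $N(t,I_0)=\norm{B(t)}_{C^{k+1}}$. The trivial estimate is
\begin{equation}\label{eq:trivial}
N(t,I_0)\leq C\omega\norm\rho_{L^2}=o(\omega^{1/2})\qquad\text{for $t\in[0,1]$}\,.
\end{equation}
On average in $I_0$ we gain a factor $\omega^{1/2}$. The argument is the one behind H\"ormander's $L^2$ bound for oscillatory integral operators, cf.~\cite[Ch.~IX, \S1]{Stein}. The non-degeneracy of the phase is precisely the twist condition.

\begin{lemma}\label{lem:L2}
For every $t\in[0,1]$ we have $\displaystyle\int_2^3N(t,I_0)^2\dd I_0\leq C\omega\norm\rho_{L^2}^2$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
Let $R_m$ and $B_m$ be the Fourier coefficients of $R$ and $B$ in the angle. Then $B_0=0$ and, for $m\neq0$,
\[
B_m(t,I)=-im\omega\int_0^tR_m(\tau,I)e^{im\Theta(\tau,I)}\dd\tau\,,\qquad
\norm{R_m(\tau)}_{C^2(J)}\leq C\abs m^{-k-4}\rho(\tau)\,.
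\]
Take a smooth $\zeta\geq0$, supported in $(1,4)$ and equal to $1$ on $[2,3]$. Expanding the square, we get
\[
\int\zeta\abs{B_m}^2\dd I=m^2\omega^2\int_0^t\!\!\int_0^t\!\!\int\zeta(I)R_m(\tau,I)\overline{R_m(\tau',I)}\,e^{im\omega(\tau-\tau')\Lambda(I)}\dd I\dd\tau\dd\tau' ,
\]
where $\Lambda(I)$ is the mean value of $h_I(I,\beta(\cdot))$ between $\tau'$ and $\tau$. We have $\Lambda'\geq q_-$ and $\norm\Lambda_{C^3}\leq C$. Integrating twice by parts when $\omega\abs{\tau-\tau'}\geq1$, we bound the innermost integral by
\[
C\abs m^{-2k-8}\rho(\tau)\rho(\tau')\,(1+\omega\abs{\tau-\tau'})^{-2} .
\]
The kernel $(1+\omega\abs\tau)^{-2}$ has integral $2/\omega$ on $\R$. By Young's inequality,
\[
\norm{B_m(t,\cdot)}_{L^2(2,3)}\leq C\abs m^{-k-3}\omega^{1/2}\norm\rho_{L^2}\,.
\]
Since $N\leq C\sum_m\abs m^{k+1}\abs{B_m}$, summation over $m$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bdd}]
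By Lemmas~\ref{lem:small} and \ref{lem:L2}, we can choose $I_0=I_0(\omega)\in[2,3]$ so that $N(t)=N(t,I_0)$ satisfies
\begin{equation}\label{eq:good}
N(1)^2+\int_0^1N(t)^2\dd t\to0\,.
\end{equation}
Consider \eqref{eq:locsys} for $t\in[0,1]$ and $(\phi,u)\in\T\times[-2,2]$. As a function of $(\phi,u)$, the variable $y$ satisfies $\norm y_{C^k}\leq C(1+N)$. By \eqref{eq:trivial}, $\norm{y/\omega}_{C^k}\to0$ uniformly in $t$, and in particular $I\in J$. The two terms of \eqref{eq:locsys} containing a square bracket are, up to sign,
\[
y\int_0^1h_{II}\Bigl(I_0+\frac{\sigma y}\omega,\beta\Bigr)\dd\sigma\qquad\text{and}\qquad
y\int_0^1R_{\theta I}\Bigl(t,\theta,I_0+\frac{\sigma y}\omega\Bigr)\dd\sigma\,.
\]
Setting $q(t)=h_{II}(I_0,\beta(t))$, the components of the vector field therefore satisfy
\[
\norm{\dot\phi-q(t)u}_{C^k}\leq C(\omega^{-1}+N+\rho)\,,\qquad
\norm{\dot u}_{C^k}\leq C(1+N)(N+\rho)\,.
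\]
By \eqref{eq:good} and Lemma~\ref{lem:small}, both right-hand sides tend to zero in $L^1(0,1)$. We apply Gronwall's inequality to the system and to its variational equations. The solutions with $\abs{u(0)}\leq1$ remain in $\abs u<2$ during $[0,1]$, and the time-one map differs by $o(1)$ in $C^k$ from
\[
(\phi,u)\mapsto(\phi+\bar qu,u)\,,\qquad\bar q=\int_0^1q(t)\dd t\in[q_-,q_+]\,.
\]
Now $B(0,\cdot)=0$, and $B(1,\cdot)\to0$ in $C^{k+1}$ by \eqref{eq:good}. So, in the variables $(\theta,y)\in\T\times[-1,1]$, the time-one map of \eqref{eq:nf} differs by $o(1)$ in $C^k$ from
\[
(\theta,y)\mapsto(\theta+\Theta(1)+\bar qy,\,y)\,.
\]
It is exact symplectic, since it comes from a Hamiltonian flow. By Theorem~\ref{th:moser}, it has a non-contractible invariant curve for every large $\omega$. The Hamiltonian \eqref{eq:nf} is $1$-periodic in time, so the solutions starting on this curve remain in $\A$ for all $t\in\R$. We conclude by Lemma~\ref{lem:trap} with $\Delta=\R$.
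\end{proof}

\section{Proof of Theorem \ref{th:unb}}

Our plan is to choose $p$ so that, at every large frequency, the Poincar\'e map resembles a standard map with a large parameter.

Write $s=s_l\in(0,3/2]$. We apply Lemma~\ref{lem:nf} with $\Ks=\{(0,\dots,0,1)\}$. Only the $l$-th parameter varies, so we regard $b$, $\beta$, $v$, $w$ and $S$ as scalars, with $b$ and $\beta$ measuring the deviation from $\Ks$. Thus $b=\omega^{s-3/2}p$. We fix $I_0$ by the condition $h_I(I_0,0)=1$, take for $J$ a neighbourhood of $I_0$, and put $\kappa=h_{II}(I_0,0)>0$.

For $(x,\dot x)\neq0$, let $\Omega$ and $\theta$ be the angular frequency and the phase of the solution of $\ddot x+x^{2n+1}=0$ through that point. Its energy is a constant multiple of $\Omega^{2+2/n}$. At any time when $\beta=v=0$, this $\theta$ is the angle in \eqref{eq:nf}, and
\begin{equation}\label{eq:Omega}
\Omega=\omega h_I(I,0)=\omega+\kappa y+O(y^2/\omega)\,.
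\end{equation}

Let $w(\theta,I_0,\beta)=\sum_mw_m(\beta)e^{im\theta}$. We claim that there are integers $0<m_1<m_2$ with
\[
w_{m_1}(0)\neq0\,,\qquad w_{m_2}(0)\neq0\,.
\]
Otherwise $w=w(\cdot,I_0,0)$ would have the form $c_0+c_1\cos(m\theta+c_2)$, and $w_\theta^2$ would be a polynomial of degree at most two in $w=X^{l+1}/(l+1)$. This is impossible, because
\[
w_\theta^2=X^{2l}Y^2=X^{2l}\Bigl(2h(I_0,0)-\frac{X^{2n+2}}{n+1}\Bigr)
\]
has degree greater than $2l+2$ in $X$.

Set $r=m_2/m_1$, $\nu_j=r^{2j}$ and $\psi(\tau)=r^{4\tau}/(4\log r)$, so that $\psi'(\tau)=r^{4\tau}$. Fix a smooth $\chi$, supported in $(1/4,3/4)$ and equal to $1$ on $[1/3,2/3]$. Given $K\geq3$ and an integer $j_0\geq1$, we put $\delta=K^{-3}$ and define, for $t\in[0,1]$,
\begin{equation}\label{eq:p}
p=\sum_{j\geq j_0}P_j\,,\qquad P_j(t)=K\delta^{-1/2}\nu_j^{-s}\,\chi(t/\delta)\cos\bigl(\delta\nu_j\psi(t/\delta)\bigr)\,.
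\end{equation}
We extend these functions by periodicity.

We shall choose first $K$ and then $j_0$. The constants $c,C>0$ depend only on $n$, $l$ and the above choices of $m_1,m_2,\chi,J$, while $C_K$ may also depend on $K$. We only consider $\omega\geq\omega_0:=r^4\nu_{j_0}$. The symbol $o(1)$ denotes a quantity which tends to zero as $j_0\to+\infty$ for fixed $K$, uniformly in $\omega\geq\omega_0$ and in the other variables.

We have $\norm{P_j^{(k)}}_{L^\infty}\leq C_K\nu_j^{k-s}$ for $k=0,1,2$. The second differences of $p$ with step $d$ are thus bounded by
\[
C_K\sum_j\nu_j^{-s}\min\{1,d^2\nu_j^2\}\leq C_K\abs d^s ,
\]
so $p\in\Zy^s$. For $0\leq\gamma<s$, we also get $\norm p_{C^\gamma}\leq C_K\sum_{j\geq j_0}\nu_j^{\gamma-s}=o(1)$.

We call an index $j\geq j_0$ \emph{low} if $r^4\nu_j\leq\omega$, and \emph{high} otherwise, and we choose
\[
\beta=\omega^{s-3/2}\sum_{j\text{ low}}P_j\,,\qquad v=\dot\beta/\omega\,.
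\]
Both vanish at $t=0$ and on $[\delta,1]$. Summing geometric series, and using $0<s\leq3/2$, we find
\[
\abs\beta+\abs{\dot\beta}\leq C_K\sum_{j\geq j_0}\nu_j^{-1/2}=o(1)\,,\qquad
\omega\abs{b-\beta}+\abs{\dot v}\leq C_K\,\omega^{-1/2} .
\]
So Lemma~\ref{lem:nf} applies for large $j_0$, and
\begin{equation}\label{eq:est}
\norm{R(t)}_{C^2}+\omega\norm{\widetilde R(t)}_{C^2}=o(1)\,,\qquad\dot\Theta=\omega(1+o(1))\,,\qquad\ddot\Theta=\omega\,o(1)\,.
\end{equation}

\begin{lemma}\label{lem:kick}
For each $K$, if $j_0$ is large enough, then for every $\omega\geq\omega_0$
\[
\max_{0\leq t\leq\delta}\norm{B(t)}_{C^1}\leq CK\qquad\text{and}\qquad\max_\phi B(\delta,\phi)\geq cK\,.
\]
\end{lemma}

\begin{proof}
\emph{Oscillatory integrals.} Let $m\geq1$, $j\geq j_0$ and $t\in[0,\delta]$. For an amplitude $a\in C^1$ supported in $[1/4,3/4]$, consider
\[
\Js^\pm_{m,j}[a]=\int_0^{t/\delta}a(\tau)e^{i\Phi_\pm(\tau)}\dd\tau\,,\qquad
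\Phi_\pm(\tau)=m\Theta(\delta\tau)\pm\delta\nu_j\psi(\tau)\,.
\]
Define $\sigma=\sigma(m,j)$ by $m\omega=r^\sigma\nu_j$. By \eqref{eq:est},
\begin{equation}\label{eq:phase}
\Phi_\pm'=\delta\nu_j\bigl(r^\sigma(1+o(1))\pm r^{4\tau}\bigr)\,,\qquad
\Phi_\pm''=\delta\nu_j\bigl(r^\sigma o(1)\pm\psi''(\tau)\bigr)\,.
\end{equation}
We call the integral \emph{resonant} if the sign is negative and $1/2<\sigma<7/2$. In this case $\abs{\Phi_-''}\geq c\delta\nu_j$, and Lemma~\ref{lem:vdc} gives
\begin{equation}\label{eq:res}
\abs{\Js^-_{m,j}[a]}\leq C(\delta\nu_j)^{-1/2}\norm a_{C^1}\,.
\end{equation}
In all other cases, on $[1/4,3/4]$ we have $\abs{\Phi_\pm'}\geq c\delta(m\omega+\nu_j)$ and $\abs{\Phi_\pm''}\leq C\delta(m\omega+\nu_j)$. One integration by parts then gives
\begin{equation}\label{eq:nonres}
\abs{\Js^\pm_{m,j}[a]}\leq C_K\,\omega^{-1}\norm a_{C^1}\,.
\end{equation}

\emph{Upper bound.} We insert in \eqref{eq:B} the three terms of $R$ given by \eqref{eq:nf}. By \eqref{eq:est}, the contribution of $\widetilde R$ is $o(1)$ in $C^1$. The other two contributions are real with zero mean, so it suffices to estimate their Fourier coefficients of index $m\geq1$.

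Let $S_m(\beta)$ be the Fourier coefficients of $S(\cdot,I_0,\beta)$. The term $\dot vS$ contributes $-im\int_0^t\ddot\beta\,S_m(\beta)e^{im\Theta}$. This is a sum, over the low indices $j$ and the two signs, of integrals $\Js^\pm_{m,j}[a]$ with
\[
\norm a_{C^1}\leq C_K\,m^{-3}\omega^{s-3/2}\nu_j^{2-s} .
\]
None of them is resonant, since $\sigma\geq4$. By \eqref{eq:nonres}, their sum has modulus at most $C_Km^{-3}\omega^{-1/2}$.

The term $\omega(b-\beta)w$ contributes
\begin{equation}\label{eq:high}
-\frac{im}2\,K\delta^{1/2}\omega^{s+1/2}\sum_{j\text{ high}}\nu_j^{-s}\bigl(\Js^+_{m,j}[a_m]+\Js^-_{m,j}[a_m]\bigr)\,,
\end{equation}
where $a_m(\tau)=\chi(\tau)w_m(\beta(\delta\tau))$ and $\norm{a_m}_{C^1}\leq Cm^{-4}$. By \eqref{eq:nonres}, the non-resonant terms again add up to at most $C_Km^{-3}\omega^{-1/2}$. For each $m$ there are at most two resonant terms. By \eqref{eq:res}, each of them is bounded by
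\[
CKm^{-3}(\omega/\nu_j)^{s+1/2}\leq CKm^{-3} .
\]
Multiplying by $m$ and summing, we obtain $\norm{B(t)}_{C^1}\leq CK+o(1)$.

\emph{Lower bound.} Take $t=\delta$. Notice that $\sigma(m_2,j)=\sigma(m_1,j)+1$ and $\sigma(m,j+1)=\sigma(m,j)-2$. Hence there are $m\in\{m_1,m_2\}$ and an integer $j$ with $\sigma(m,j)\in[3/2,5/2]$. This $j$ is a high index, because $\nu_j>r^{-4}\omega\geq\nu_{j_0}$. For this $m$, it gives the only resonant term in \eqref{eq:high}.

Put $\lambda=\delta\nu_j$, so that $\lambda^{-1}=o(1)$. By \eqref{eq:phase}, the phase $\Phi_-$ has a unique critical point $\tau_*=\sigma/4+o(1)$, and $\chi=1$ in a neighbourhood of $\tau_*$ of fixed size. Let $M>0$ be fixed. Where $\abs{\tau-\tau_*}\geq M\lambda^{-1/2}$, the derivative $\Phi_-'$ is monotone and $\abs{\Phi_-'}\geq cM\lambda^{1/2}$. By Lemma~\ref{lem:vdc}, this region contributes at most $CM^{-1}\lambda^{-1/2}$ to $\Js^-_{m,j}[a_m]$. By \eqref{eq:phase} and Taylor's formula, the remaining region contributes
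\[
\lambda^{-1/2}e^{i\Phi_-(\tau_*)}\Bigl(w_m(0)\int_{-M}^Me^{-i\psi''(\tau_*)\xi^2/2}\dd\xi+o(1)\Bigr)\,.
\]
The last integral has modulus $\sqrt{2\pi/\psi''(\tau_*)}+O(1/M)$, and $w_m(0)\neq0$. Taking $M$ large, independently of $K$, we get $\abs{\Js^-_{m,j}[a_m]}\geq c(\delta\nu_j)^{-1/2}$ for large $j_0$.

Since $\omega/\nu_j\geq1/m_2$, the $m$-th Fourier coefficient of $B(\delta,\cdot)$ has modulus at least $cK-o(1)$. The Fourier coefficients of a real function with zero mean are bounded by twice its maximum, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:map}
For a suitable $K$ and all large $j_0$, the following holds for every $\omega\geq\omega_0$. There are $\alpha\in\R$ and a continuous $G\colon\T\to\R$, with $\min G\leq0$ and $\max G\geq60$, such that each solution of \eqref{eq:ex} with $\omega\leq\Omega(0)\leq\omega+20$ remains in $\A$ during $[0,1]$ and satisfies
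\begin{align}
\abs{\Omega(1)-\Omega(0)-G(\theta(0))}&\leq1\,,\label{eq:map1}\\
\abs{\theta(1)-\theta(0)-\alpha-(1-\delta)\Omega(1)}&\leq1\,.\label{eq:map2}
\end{align}
Here $\theta$ is lifted to $\R$ along the flow of \eqref{eq:nf}.
\end{lemma}

\begin{proof}
By \eqref{eq:Omega}, $\abs{u(0)}=\abs{y(0)}\leq C$. As long as $t\leq\delta$ and $\abs u\leq K$, Lemma~\ref{lem:kick} gives $\abs y\leq CK$. Then $I\in J$ for large $j_0$, and \eqref{eq:locsys} and \eqref{eq:est} yield
\[
\abs{\dot\phi}\leq CK\,,\qquad\abs{\dot u}\leq CK^2 .
\]
Since $\delta=K^{-3}$, for large $K$ the bound $\abs u<K$ persists on the whole of $[0,\delta]$, and
\[
\abs{\phi(\delta)-\theta(0)}\leq CK^{-2}\,,\qquad\abs{u(\delta)-y(0)}\leq CK^{-1} .
\]
Using $\abs{B_\phi}\leq CK$, we deduce $\abs{y(\delta)-y(0)-B(\delta,\theta(0))}\leq CK^{-1}$. By \eqref{eq:Omega},
\[
\abs{\Omega(\delta)-\Omega(0)-\kappa B(\delta,\theta(0))}\leq CK^{-1}+o(1)\,.
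\]
On $[\delta,1]$ we have $p=0$, so $\Omega$ is constant and $\dot\theta=\Omega$. The assertion follows with $G=\kappa B(\delta,\cdot)$ and $\alpha=\Theta(\delta)$, taking first $K$ and then $j_0$ large. Indeed $G$ has zero mean, and $\max G\geq c\kappa K$ by Lemma~\ref{lem:kick}.
\end{proof}

The last step is an argument of stretching along paths, in the spirit of \cite{PZ}.

\begin{proof}[Proof of Theorem \ref{th:unb}]
Fix $K$ and $j_0$ as in Lemma~\ref{lem:map}, with $j_0$ so large that $p$ is as small as required. Applying Lemma~\ref{lem:trap} to the curves $\Omega(0)=\omega$, with $\Delta=[0,1]$, and using periodicity, we see that all solutions are global. Let $\Pi$ be the Poincar\'e map.

We say that a path is \emph{$\omega$-admissible} if it lies in the ring $\omega\leq\Omega\leq\omega+20$ and the range of its lifted angle is an interval of length exactly $2\pi$. We claim that, for $\omega\geq\omega_0$, the image under $\Pi$ of an $\omega$-admissible path contains an $(\omega+30)$-admissible subpath.

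Along the given path, $G$ attains both its minimum and its maximum. By \eqref{eq:map1}, the image contains a point with $\Omega\leq\omega+21$ and a point with $\Omega\geq\omega+59$. It therefore has a subpath contained in the ring $\omega+30\leq\Omega\leq\omega+50$ and joining its two boundary curves. By \eqref{eq:map2}, the lifted angles at the ends of this subpath differ by at least
\[
20(1-\delta)-2\pi-2>2\pi\,.
\]
A further restriction gives an $(\omega+30)$-admissible path, as claimed.

Starting from any $\omega_0$-admissible path and iterating the claim, we obtain a nested sequence of nonempty compact parameter intervals. A parameter in their intersection gives a solution with
\[
\omega_0+30k\leq\Omega(k)\leq\omega_0+30k+20\qquad\text{for every integer $k\geq0$}\,.
\]
By Lemma~\ref{lem:map} with $\omega=\omega_0+30k$, this solution satisfies $c\leq\abs Z\leq C$ during $[k,k+1]$. On that interval $\dot x^2+x^{2n+2}$ is thus comparable to $(\omega_0+30k)^{2+2/n}$, which proves \eqref{eq:growth}.
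\end{proof}

\end{document}
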